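\documentclass[11pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\Pb}{\mathbb P}
\newcommand{\Eb}{\mathbb E}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\Rot}{\mathsf R}
\newcommand{\hyp}{{}_2F_1}

\title{The optimal error term for half-plane arm probabilities\\ in critical planar percolation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For critical site percolation on the triangular lattice and every $j\ge1$, we show that the probability of $j$ half-plane arms reaching distance $n$ equals $Cn^{-j(j+1)/6}(1+O(1/n))$. Du, Gao, Li and Zhuang obtained this expansion with relative error $O(n^{-c})$ for an unspecified $c>0$. In their setting the order $1/n$ is the best possible. The proof is an induction on the number of arms through a discrete contour integral, and uses no rate of convergence to ${\rm SLE}_6$.
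\end{abstract}

\section{Introduction}
Since Smirnov's proof of conformal invariance \cite{Sm}, a great deal has been learned about the scaling limit of critical site percolation on the triangular lattice. Much less is known about how closely the lattice model follows that limit. Arm probabilities are a demanding test, because they involve every scale between the mesh and the size of the domain.

Smirnov and Werner \cite{SW} showed that the probability of $j$ arms in a half-plane, from a fixed radius to radius $n$, is
\begin{equation}\label{eq:SW}
n^{-\beta_j+o(1)},\qquad \beta_j=j(j+1)/6,
\end{equation}
provided the inner boundary leaves room for $j$ arms. Schramm \cite[Problem 3.1]{Sch} asked for sharper estimates. For $j=2,3$, bounds up to constants are classical \cite[Theorem 24]{No}. Polynomial rates in Cardy's formula were proved by Mendelson, Nachmias and Watson \cite{MNW} and by Binder, Chayes and Lei \cite{BCL}, and in \cite{MNW} the factor $n^{o(1)}$ was reduced to $e^{O(\sqrt{\log\log n})}$ for $j=1$.

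The strongest result we know of is due to Du, Gao, Li and Zhuang \cite[Theorem 1.1]{DGLZ}: for every $j$ the probability equals $Cn^{-\beta_j}(1+O(n^{-c}))$. Their exponent $c>0$ depends on $j$ and is not explicit. It comes from coupling arguments and from the polynomial convergence of the exploration path to ${\rm SLE}_6$, due to Binder and Richards \cite{BR}. In this paper we show that one can take $c=1$ for all $j$, and that no better bound holds.

\subsection{Main results}
Let $\omega=e^{i\pi/3}$. Color the sites of $\mathbb T=\mathbb Z+\omega\mathbb Z$, or equivalently the dual hexagons, red or blue independently with probability $1/2$. The half-plane consists of the sites with positive imaginary part. As in \cite{DGLZ}, a \emph{discretization} is any non-crossing family of paths $C_n^+$ on the hexagonal lattice, indexed by real $n\ge1$, such that $C_n^+$ follows the upper semicircle of radius $n$ within a bounded distance.

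Let $b_j(r,n)$ be the probability that $j$ disjoint monochromatic paths cross the semi-annulus from $C_r^+$ to $C_n^+$, with colors red, blue, red, \dots\ in counterclockwise order. Define $h_j(r,n)$ in the same way, with paths in the half-disk that start from the segment $[-r,r]$.

\begin{theorem}\label{thm:main}
For every $j\ge1$, $r\ge1$ and every discretization, there are $C_b,C_h\ge0$ such that, as the real number $n$ tends to infinity,
\[
b_j(r,n)=C_b\,n^{-\beta_j}\big(1+O(n^{-1})\big),\qquad
h_j(r,n)=C_h\,n^{-\beta_j}\big(1+O(n^{-1})\big).
\]
The constants $C_b,C_h$ depend only on $j$ and the inner boundary. Each is positive unless the corresponding event is impossible for large $n$.
\end{theorem}

We deduce this from an estimate that is uniform in the inner boundary. A \emph{gate} is a simple path of $\mathbb T$ whose endpoints are real and whose other sites lie in the half-plane. For a gate $I$ surrounded by a gate $J$, let $\mathcal E_j(I,J)$ be the event that $j$ disjoint monochromatic paths of half-plane sites, colored as above, join $I$ to $J$ in the closed region between them.

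\begin{theorem}\label{thm:unif}
Let $j\ge1$ and $r\ge1$. For every gate $I\subset\{|z|\le r\}$ there is $c_j(I)\ge0$ with the following property. If $L\ge1$, $n>r+L$, and $J\subset\{n-L\le|z|\le n+L\}$ is a gate surrounding $I$, then
\[
\big|\Pb[\mathcal E_j(I,J)]-c_j(I)\,n^{-\beta_j}\big|\le C\,(r/n)^{\beta_j+1},
\]
where $C$ depends only on $j$ and $L$.
\end{theorem}

The error term in Theorem~\ref{thm:main} cannot be improved, for an elementary reason.

\begin{proposition}\label{prop:opt}
Take any discretization with $C_b>0$. For $a\ge0$, form a new one by replacing $C_n^+$ with $C_{n+a}^+$ for all $n>r$. The relative error in the expansion of $b_j$ is then $o(1/n)$ for at most one value of $a$, and has exact order $1/n$ for every large $a$. The same holds for $h_j$.
\end{proposition}

\subsection{Comments}
The event of $j$ arms is the event that $m=j+1$ interfaces reach the outer boundary. We let one interface end at a variable point instead, which gives a two-dimensional space of discretely holomorphic observables. We integrate them around the half-disk against a hypergeometric kernel. The two corners produce the probability of $m$ interfaces, while the neighborhood of the origin produces probabilities of $m-1$ interfaces. This allows an induction on $m$, provided that arbitrary inner boundary conditions are admitted.

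The observables satisfy only half of the Cauchy--Riemann equations, so every triangle contributes an error. Bounding these errors by arm probabilities is not enough to reach $1/n$. The errors of adjacent triangles combine into a second difference, and we show in Proposition~\ref{prop:second} that second differences at distance $d$ from the boundary are $O(d^{-8/7})$. What matters is that this is summable in $d$. The proof is a second induction on the number of interfaces, this time around an interior point.

The loop configurations with a movable endpoint, and the local argument for discrete holomorphicity, are those of Khristoforov and Smirnov \cite{KS}. They also anticipate observables for larger link patterns; one that encodes Schramm's formula appears in \cite{KSS}. Approximate Cauchy formulas are the basis of \cite{MNW,BCL}. Our ``states'' are the link states of the Temperley--Lieb algebra, and the twisted version in Section~\ref{sec:second} is familiar from its affine analogue \cite{GL}. No representation theory is used.

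\begin{remark}
We do not improve the whole-plane results of \cite{DGLZ}. The optimal error term for the whole-plane polychromatic events is left open.
\end{remark}

Section~\ref{sec:prelim} fixes the setting. Section~\ref{sec:obs} introduces the observables and states the second-difference estimate. The main results are proved in Section~\ref{sec:main}, and the second-difference estimate in Section~\ref{sec:second}. Two technical lemmas are proved in the appendices.

\section{Notation and preparatory results}\label{sec:prelim}
\subsection{Notation and conventions}
We write $\tau=\omega^2$ and $\lambda_m=m(m-1)/6$, so that $\beta_j=\lambda_{j+1}$. When $m$ is fixed,
\[
\gamma=(m-1)/3=\lambda_m-\lambda_{m-1}.
\]
Constants $C,c>0$ may change from line to line, and depend only on the number of arms unless stated otherwise. The open disk with center $x$ and radius $r$ is $B(x,r)$. A \emph{triangle} is a face of $\mathbb T$, and its boundary is oriented counterclockwise.

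\subsection{Configurations, probes and states}
Consider a region made of finitely many triangles. A \emph{configuration} is a set $\xi$ of edges such that every triangle has an even number of sides in $\xi$. We sometimes designate one triangle as the \emph{source}; it must then have an odd number. In each triangle with two sides in $\xi$, join their midpoints. The resulting disjoint curves are the \emph{strands}, and the boundary edges in $\xi$ are the \emph{ends}. Each boundary edge is either \emph{free}, or \emph{prescribed} to be or not to be an end. We always choose $\xi$ uniformly subject to the prescriptions.

A site is \emph{free} if it lies on no prescribed edge. For a set $\chi$ of sites, let $\partial\chi$ be the set of edges with exactly one endpoint in $\chi$. Our regions are simply connected with a connected prescribed boundary, or are annuli with a prescribed inner boundary. In either case
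\begin{equation}\label{eq:gauge}
\xi\ \text{ has the law of }\ \xi_0\,\triangle\,\partial\chi,
\end{equation}
where $\xi_0$ is any fixed configuration and $\chi$ is a uniform set of free sites. If both boundaries of an annulus are prescribed, the inner one counts here as one additional free site. We use the following consequences throughout.
\begin{itemize}
\item The restrictions of $\xi$ to subgraphs without a common free site are independent.
\item The law of $\xi$ between the inner boundary and a given curve does not depend on the outer boundary beyond that curve. In an annulus, the law away from the inner boundary depends on the inner ends only through the parity of their number.
\item On a subgraph in which every cycle has an even number of edges in $\xi_0$, the set $\xi$ consists of the bichromatic edges of a coloring that is critical percolation on the free sites.
\end{itemize}

Let $e$ be a side of the source $t$. A \emph{probe at $e$} is a point at the midpoint of $e$, connected as follows. If one side of $t$ is in $\xi$, the strand arriving through that side ends at the probe. If all three are, the strand arriving through $e$ ends at the probe and the other two are joined inside $t$. When $e$ is shared by $t$ and $t'$, toggling $e$ moves the source to $t'$ and preserves all connections. The law of the connections therefore depends on $e$ alone. When $e$ is a boundary edge, toggling it removes the source.

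Suppose that the inner boundary of the region is that of a polygon $K$ containing the origin. An \emph{$m$-state} prescribes the ends on this boundary, together with non-crossing arcs in $K$. These arcs join $m$ of the ends, the \emph{defects}, to the origin, and join the other ends in pairs by \emph{wires}. Only the ends, the defects and the pairing are recorded. Following strands and wires from a defect gives a \emph{leg}. It stops on the outer boundary, at the probe, or at another defect. In the last case we say that two legs are \emph{joined}.

\subsection{Some classical tools}
We use the following estimates, valid for all $1\le r\le R$ and $\varepsilon>0$, with $C$ depending on $\varepsilon$. They follow from \cite{SW} and quasi-multiplicativity; see \cite[Sections 4 and 5]{No}.
\begin{itemize}
\item A semi-annulus with radii $r,R$ is crossed by $k$ alternating arms with probability at most $C(r/R)^{\beta_k-\varepsilon}$. For $k=2$ one may take $\varepsilon=0$.
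\item An annulus with radii $r,R$ is crossed by one arm, by two arms of opposite colors, or by four alternating arms with probability at most $C(r/R)^c$, $C(r/R)^{1/4-\varepsilon}$ and $C(r/R)^{5/4-\varepsilon}$, respectively.
\end{itemize}
Appendix~\ref{app:A} translates them into the following form. Put $\varepsilon_3=0$, and $\varepsilon_k=1/10$ for $k\ne3$.

\begin{lemma}\label{lem:arms}
In the following statements the radii are $1\le r\le R$, the set to be crossed does not contain the source, and its only prescribed edges are the real edges in (i) and (iii), which are not ends.
\begin{enumerate}
\item[(i)] At least $k$ strands cross a semi-annulus with probability at most $C(r/R)^{\lambda_k-\varepsilon_k}$.
\item[(ii)] At least two strands cross an annulus with probability at most $C(r/R)^{1/5}$, and at least four with probability at most $C(r/R)^{6/5}$. This holds for either parity of the number of crossings.
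\item[(iii)] Suppose the region lies in $\{\re z\le x+2,\ \im z\ge0\}$, with $x\in\mathbb Z$. At least two strands run from distance $r$ to distance $R$ from $x$ with probability at most $C(r/R)^{3/2}$.
\end{enumerate}
\end{lemma}

\section{Observables and their differences}\label{sec:obs}
\subsection{The half-plane observables}
For an integer $s\ge100$, let $H_s$ be the trapezoid with vertices $s,s\omega,s\omega^2,-s$. Its \emph{top} consists of its three non-real sides. For an integer $n\ge10s$, let $J_n$ be a shortest gate from $-n$ to $n$ within distance $2$ of the circle $|z|=n$. Let $D$ be the region between the top of $H_s$ and $J_n$. Its real edges are prescribed not to be ends, and the edges of $J_n$ are free. The top of $H_s$ carries an $m$-state $\sigma$, whose legs are numbered $1,\dots,m$ from left to right. In the absence of a source, set
\[
Z_n(\sigma)=\Pb[\text{all $m$ legs end on }J_n].
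\]

With a probe at an edge $e$ of $D$, there are three kinds of \emph{outcome} $X_e$:
\begin{itemize}
\item $A_i$, for $1\le i\le m$: leg $i$ ends at the probe and the others end on $J_n$;
\item $B_i$, for $0\le i\le m$: all legs end on $J_n$, and the probe is connected to a point of $J_n$ with exactly $i$ legs on its left;
\item $\varnothing$: two legs are joined.
\end{itemize}
Let $W$ be the space of the functions $w_{x,y}$ on outcomes, $x,y\in\mathbb C$, given by
\[
w_{x,y}(A_i)=y(\omega^i+\omega^{i-1}),\qquad w_{x,y}(B_i)=x\omega^{-i}+y\omega^i,\qquad w_{x,y}(\varnothing)=0.
\]

\begin{lemma}\label{lem:holo}
Let $e_0,e_1,e_2$ be the sides of a triangle $t$ of $D$ in counterclockwise order. Then $\sum_k\tau^k\,\Eb[w(X_{e_k})]=0$ for every $w\in W$.
\end{lemma}
\begin{proof}
We check the identity for each configuration with source $t$. The three outcomes coincide if only one side of $t$ is in $\xi$, if two of the three curves leaving $t$ close up into a loop, or if two legs are joined without passing through $t$. Otherwise three disjoint curves run from $t$ to defects or to $J_n$, and the remaining legs end on $J_n$. If all three curves reach defects, or all three reach $J_n$, the outcomes again coincide.

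If exactly two reach defects, these defects are consecutive by planarity, and the outcomes in counterclockwise order are $A_i,A_{i+1},\varnothing$. If exactly one does, they are $A_i,B_i,B_{i-1}$. Since $\omega^3=-1$,
\[
w(A_i)+\tau w(A_{i+1})=0,\qquad w(A_i)+\tau w(B_i)+\tau^2w(B_{i-1})=0.\qedhere
\]
\end{proof}

\subsection{Second differences}
Let $t,t'$ be triangles with a common side $e_0$ of midpoint $o$. Let $e_0,e_1,e_2$ be the sides of $t$ in counterclockwise order, and let $e_k'$ be the image of $e_k$ under the half-turn about $o$. For $R$ a power of $3$, let $Q_R$ be the dilation of the rhombus $t\cup t'$ by the factor $R$ about $o$. It is a union of triangles. Given a probe in $Q_R$, the \emph{pattern} in $Q_R$ is the set of ends on $\partial Q_R$, together with the way in which these ends and the probe are paired inside $Q_R$. Let $\mu_e$ be its law when the boundary is free and the probe is at $e$.

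\begin{proposition}\label{prop:second}
For $R\ge3$ and $k=1,2$, in total variation norm,
\[
\|\mu_{e_k}-\mu_{e_0}\|\le CR^{-1/5},\qquad \|\mu_{e_k}+\mu_{e_k'}-2\mu_{e_0}\|\le CR^{-8/7}.
\]
\end{proposition}

The proof is postponed to Section~\ref{sec:second}. We now derive the form in which it is used. Tile the half-plane by translates of the rhombus with vertices $0,1,1+\omega,\omega$. For a tile $\diamond$ with center $o$ and at least one triangle in $D$, put $d=1+\operatorname{dist}(o,\partial D)$. Let $Q$ be the largest $Q_R$ around $o$ with $3\le R\le d/100$. If there is none, $Q$ stands for the source triangle.

Let $z\mapsto w_z\in W$ be holomorphic on $B(o,\ell)$, where $\ell\ge\max(2,d/20)$. Set
\begin{equation}\label{eq:It}
\Psi_e(z)=\Eb[w_z(X_e)],\qquad I_t=\sum_{e\subset\partial t}\int_e\Psi_e(z)\,dz,\qquad I_\diamond=\sum_{t\subset\diamond\cap D}I_t.
\end{equation}
Write $\Psi(z\,|\,\mathsf p)$ for the conditional expectation of $w_z(X_e)$ given that the pattern in $Q$ is $\mathsf p$; it does not depend on $e$. Let $\osc$ be the supremum of $|\Psi(z\,|\,\mathsf p)-\Psi(z\,|\,\mathsf p')|$ over $z\in B(o,\ell)$ and over patterns $\mathsf p,\mathsf p'$ with the same ends. In bounding $\osc$, we may use the same configuration outside $Q$ for both patterns.

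\begin{lemma}\label{lem:tile}
We have $|I_\diamond|\le C\ell^{-1}d^{-8/7}\osc$. The same holds if $\Psi$ is the difference of two functions as in \eqref{eq:It}, for two values of $n$ that give the same $d$.
\end{lemma}
\begin{proof}
Put $\varphi_k=\Psi_{e_k}-\Psi_{e_0}$ and $\tilde\varphi_k=\Psi_{e'_k}-\Psi_{e_0}$. The laws $\mu_e$ in Proposition~\ref{prop:second} have the same marginal on the set of ends. Hence, on $B(o,\ell)$,
\[
|\varphi_k|+|\tilde\varphi_k|\le Cd^{-1/5}\osc,\qquad|\varphi_k+\tilde\varphi_k|\le Cd^{-8/7}\osc.
\]
When $Q$ is a triangle, $d$ is bounded and these bounds are immediate. By Cauchy's theorem $I_t=\sum_{k}\int_{e_k}\varphi_k\,dz$, and by Lemma~\ref{lem:holo} $\sum_k\varphi_k(o)\int_{e_k}dz=0$. Taylor's formula and Cauchy's estimates give
\[
I_t=\sum_{k=1,2}\varphi_k'(o)\int_{e_k}(z-o)\,dz+O(\ell^{-2}d^{-1/5}\osc).
\]
If only one triangle of $\diamond$ lies in $D$, then $d=1$ and we are done. Otherwise add the same expansion for $t'$. The integral of $(z-o)\,dz$ is invariant under the half-turn, so the main terms involve only $(\varphi_k+\tilde\varphi_k)'(o)=O(\ell^{-1}d^{-8/7}\osc)$. The remainder is also of this order, because $d\le20\ell$.
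\end{proof}

\section{Proof of main theorems}\label{sec:main}
The theorems will follow from this statement.

\begin{proposition}\label{prop:states}
Let $m\ge1$. For every $m$-state $\sigma$ on $H_s$ there is $c(\sigma)\in[0,Cs^{\lambda_m}]$ such that
\[
|n^{\lambda_m}Z_n(\sigma)-c(\sigma)|\le Cs^{\lambda_m+1}/n\qquad\text{for all }n\ge10s.
\]
\end{proposition}

For $m=1$ this is trivial, since $Z_n=1$. In Sections~\ref{sec:contour} and~\ref{sec:ind} we fix $m\ge2$, assume the proposition for $m-1$, and write $\lambda=\lambda_m$ and $\lambda'=\lambda_{m-1}$.

\subsection{A contour identity}\label{sec:contour}
The following kernel is constructed in Appendix~\ref{app:B}. We write $g(\zeta;X)$ for the value of $g(\zeta)\in W$ at the outcome $X$.

\begin{lemma}\label{lem:kernel}
There is a holomorphic map $g$ from the upper half-plane to $W$, which continues analytically across $(-1,0)$ and $(0,1)$, with the following properties.
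\begin{enumerate}
\item[(a)] $g(-\bar\zeta;A_{m+1-i})=-\overline{g(\zeta;A_i)}$ and $g(-\bar\zeta;B_{m-i})=-\overline{g(\zeta;B_i)}$.
\item[(b)] Each form $g(\zeta;B_i)\,d\zeta$ is real along the unit semicircle. The functions $g(\zeta;A_m)$ and $g(\zeta;B_m)$ are real on $(0,1)$.
\item[(c)] Near $\zeta=1$ we have $g=f_0\mathbf w_0+f_1\mathbf w_1$, where $\mathbf w_0,\mathbf w_1\in W$ are constant,
\[
\mathbf w_0(A_m)=\mathbf w_0(B_m)=\mathbf w_0(B_{m-1})=1,\qquad f_0=\frac{\varkappa}{1-\zeta}+O(1),\qquad f_1=O(|1-\zeta|^{1/3}),
\]
and $\varkappa>0$.
\item[(d)] Near $\zeta=0$,
\[
g(\zeta;A_i)=\omega^{i-m}\zeta^{\gamma-1}(1+O(|\zeta|^2)),\qquad g(\zeta;B_i)=O(|\zeta|^{\gamma-1}+|\zeta|^{2/3-\gamma}).
\]
\end{enumerate}
The bounds in (c) and (d) also hold for the continuations.
\end{lemma}

Let $n\ge1000s$, and put
\[
g_n(z)=n^{\lambda-1}g(z/n),\qquad G_n(z)=\int_{in}^zg_n(z')\,dz'.
\]
At the two corners, where $G_n$ is singular, define $G_n(\pm n)=G_n(\pm(n-1))$. For an oriented edge $e=(x,y)$ let
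\[
\Phi(e)=\Eb\big[G_n(y;X_e)-G_n(x;X_e)\big],\qquad I_t=\sum_{e\subset\partial t}\Phi(e).
\]
Unless $t$ touches a corner, this agrees with \eqref{eq:It} for $w_z=g_n(z)$. Let $I_{\rm in}$ be the sum of $\Phi(e)$ along the top of $H_s$, from right to left. Finally, let $q$ be the probability that, without a source, all legs reach the top of $H_{\lfloor n/400\rfloor}$.

\begin{lemma}\label{lem:contour}
We have $\pi\varkappa\,n^\lambda Z_n(\sigma)=\im\big(I_{\rm in}+\sum_{t\subset D}I_t\big)+O(n^{\lambda-1}q)$.
\end{lemma}
\begin{proof}
Interior edges cancel. Thus $I_{\rm in}+\sum_tI_t$ is the sum of $\Phi(e)$ over the two real sides of $D$ and over $J_n$, traversed from $n$ to $-n$. If $e\subset[s,n]$, planarity forces $X_e\in\{A_m,B_m,\varnothing\}$, so $\Phi(e)$ is real by (b). By (a), the same holds on $[-n,-s]$.

For $e\subset J_n$, toggling $e$ produces a uniform configuration without source. We use one such configuration for all these edges. If two of its legs are joined, every $X_e$ is $\varnothing$. Otherwise, let $(x_i,y_i)$ be the oriented edge at which leg $i$ ends. The outcome is $A_i$ on this edge, and $B_i$ on every other edge with exactly $i$ legs on its left. The sum along $J_n$ therefore telescopes to
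\[
G_n(-n;B_0)-G_n(n;B_m)+\sum_{i=1}^mE_i,
\]
where
\[
E_i=\big[G_n(x_i;B_i)-G_n(x_i;A_i)\big]-\big[G_n(y_i;B_{i-1})-G_n(y_i;A_i)\big].
\]
By (b), each $G_n(\cdot\,;B_i)$ is real on the semicircle. Passing from the semicircle to $(0,n)$ by a quarter-turn around the pole gives $\im G_n(n;B_m)=-\pi\varkappa n^\lambda/2$. By (a), $\im G_n(-n;B_0)=\pi\varkappa n^\lambda/2$. This is the main term.

It remains to bound $\im E_i$. By symmetry, suppose that leg $i$ ends in the right half of $J_n$, and let $\varrho=1+|x_i-n|$. Moving $x_i$ and $y_i$ to one nearby point of the semicircle makes $E_i$ real. Hence $|\im E_i|\le Cn^\lambda/\varrho$. For $i=m$ the $\mathbf w_0$ component cancels in both brackets, so $|\im E_m|\le Cn^{\lambda-1}$. This contributes $O(n^{\lambda-1}q)$, because $Z_n\le q$.

For $i<m$, legs $i$ and $m$ both end within $C\varrho$ of the corner. By Lemma~\ref{lem:arms}(iii) and independence, the probability that all legs end on $J_n$, two of them this close to the corner, is at most $Cq(\varrho/n)^{3/2}$. The sum of $n^\lambda\varrho^{-1}q(\varrho/n)^{3/2}$ over dyadic $\varrho\le4n$ is $O(n^{\lambda-1}q)$.
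\end{proof}

\subsection{Proof of Proposition~\ref{prop:states}}\label{sec:ind}
Let $1000s\le n\le n'\le2n$. We compare the identities of Lemma~\ref{lem:contour} for $n$ and $n'$, and show that
\begin{equation}\label{eq:goal}
|n^\lambda Z_n(\sigma)-n'^\lambda Z_{n'}(\sigma)|\le Cs^{\lambda+1}/n+Cn^{\lambda-1}q.
\end{equation}
In both regions, call a tile \emph{near} if $|o|\le n/100$, and \emph{far} otherwise. We apply Lemma~\ref{lem:tile} with $\ell$ equal to one tenth of the distance from $o$ to the set consisting of the origin and the two corners. For given $\ell_0$ and $k$, there are $O(\ell_0)$ tiles with $\ell\in[\ell_0,2\ell_0]$ and $d\in[k,k+1]$. Consequently
\begin{equation}\label{eq:count}
\sum_{\ell\in[\ell_0,2\ell_0]}\ell^{-1}d^{-8/7}\le C,\qquad
\sum_{\ell\in[\ell_0,2\ell_0]}\ell^{-1}d^{-8/7}\,\frac d\ell\le C\ell_0^{-1/7}.
\end{equation}

\medskip\noindent\emph{Step 1: far tiles.}
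We treat $n$; the argument for $n'$ is the same. For a probe in a far tile, the outcome is $\varnothing$ unless the event defining $q$ occurs, and this event is independent of the pattern in $Q$. At distance at least $n/10$ from the corners, we thus have $\osc\le Cn^{\lambda-1}q$.

Now let $\varrho=1+|o-n|\le1+n/10$, and decompose $g$ as in (c). The $\mathbf w_1$ component contributes at most $Cn^{\lambda-1}(\varrho/n)^{1/3}q$ to $\osc$. For the other component, choose a connected set $U$ of triangles within $C\varrho$ of the corner that contains $Q$ and has a side on $[s,n]$. Until they enter $U$, the legs do not depend on the pattern in $Q$.

Suppose that at most one leg enters $U$. If two of the others are joined, the outcome is $\varnothing$ for every pattern. If not, they end on $J_n$ and leave $U$ on their right, so the outcome is $A_m$, $B_m$ or $B_{m-1}$ for every pattern. In both cases $\mathbf w_0(X_e)$ does not depend on the pattern. By Lemma~\ref{lem:arms}(iii), the $\mathbf w_0$ component therefore contributes at most $Cn^\lambda\varrho^{-1}(\varrho/n)^{3/2}q$. Altogether,
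\[
\osc\le Cn^{\lambda-1}(\varrho/n)^{1/3}q.
\]

Lemma~\ref{lem:tile} does not cover the boundedly many triangles with $\varrho\le30$. Along their sides, the increments of $G_n$ have the form $O(n^\lambda)\mathbf w_0+O(n^{\lambda-1})\mathbf w_1$, and the three increments sum to zero. The preceding argument then gives $I_t=O(n^{\lambda-1}q)$ directly. The left corner is symmetric. By \eqref{eq:count}, the far tiles contribute $O(n^{\lambda-1}q)$ in total.

\medskip\noindent\emph{Step 2: use of the induction hypothesis.}
Put the probe in a near tile with center $o$. Let $S_0$ be the smallest number $2^ks$ with $S_0\ge4|o|$. The configuration in $H_{S_0}$ has the same law for $n$ and $n'$. Let $\mathcal C$ record its ends on the top of $H_{S_0}$, and the connections among these ends, the defects and the probe. Set
\[
Y(z)=\Eb_n[g_n(z;X_e)\mid\mathcal C]-\Eb_{n'}[g_{n'}(z;X_e)\mid\mathcal C].
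\]
We claim that
\begin{equation}\label{eq:Y}
|Y(z)|\le C|o|^\lambda/n\qquad\text{for }|z-o|\le|o|/10.
\end{equation}

An outcome $B_i$ requires $m+1$ strands from $H_{S_0}$ to distance $n/2$. Since $\lambda_{m+1}=\lambda+\gamma+1/3$, property (d) and Lemma~\ref{lem:arms}(i) bound its contribution by
\[
Cn^{\lambda-1}(|o|/n)^{\lambda-\varepsilon_{m+1}}\Big[(|o|/n)^{2\gamma-2/3}+|o|/n\Big]\le C|o|^\lambda/n.
\]
For $m=2$ this uses $\varepsilon_3=0$.

For $A_i$, consider the radii $S=2^kS_0\le n/10$. Let $\mathcal A_S$ be the event that $S$ is the first of them for which the probe is connected to a defect inside $H_S$, that this is defect $i$, and that the other legs reach the top of $H_S$. On $\mathcal A_S$ the configuration defines an $(m-1)$-state $\sigma_S$ on $H_S$. As long as the probe is not connected to a defect and no two legs are joined, $m+1$ strands must cross. Hence $\Pb[\mathcal A_S\mid\mathcal C]\le C(S_0/S)^\theta$ with $\theta=\lambda_{m+1}-\varepsilon_{m+1}$, and
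\[
\Pb_n[A_i\mid\mathcal C]=\sum_S\Eb\big[Z_n(\sigma_S)\mathbf 1_{\mathcal A_S}\mid\mathcal C\big]+O\big((S_0/n)^\theta\big).
\]
The same formula, with the same events and states, holds for $n'$. If $m\ge3$, then $\theta\ge\lambda'+3/2$, and we apply the induction hypothesis to each term and sum a geometric series. If $m=2$, then $\lambda'=0$, $\theta=1$ and $Z_n(\sigma_S)=Z_{n'}(\sigma_S)=1$. In both cases,
\[
n^{\lambda'}\Pb_n[A_i\mid\mathcal C]\le CS_0^{\lambda'},\qquad
\big|n^{\lambda'}\Pb_n[A_i\mid\mathcal C]-n'^{\lambda'}\Pb_{n'}[A_i\mid\mathcal C]\big|\le CS_0^{\lambda'+1}/n.
\]
By (d), $g_n(z;A_i)=\omega^{i-m}z^{\gamma-1}n^{\lambda'}(1+O(|z/n|^2))$. This proves \eqref{eq:Y}.

\medskip\noindent\emph{Step 3: near tiles and the inner boundary.}
The top of $H_s$ has $3s$ edges. By \eqref{eq:Y}, the two values of $I_{\rm in}$ differ by $O(s^{\lambda+1}/n)$.

For near tiles, apply Lemma~\ref{lem:tile} to the difference $\Psi_e(z)=\Eb[Y(z)]$. If $|o|\le8s$, then $\osc\le Cs^\lambda/n$. Suppose that $|o|>8s$, so that $d$ is comparable to $\im o$. Then $Y$ vanishes unless $m$ strands run from $H_s$ to distance $|o|/2$.

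If also $\im o\le|o|/100$, consider the semi-annulus centered at $\re o$ with radii $10\im o$ and $|o|/4$. An odd number of strands cross it. If only one does, that strand is connected to the probe whatever the pattern in $Q$, so $\mathcal C$ does not depend on the pattern. The two crossing events concern disjoint sets away from $Q$. Lemma~\ref{lem:arms}(i) thus gives, for all near tiles with $|o|>8s$,
\[
\osc\le C\,\frac{|o|^\lambda}{n}\Big(\frac s{|o|}\Big)^{\lambda-1/10}\frac d{|o|}\le C\,\frac{s^\lambda}{n}\,\ell^{1/10}\,\frac d\ell.
\]
Since $1/10<1/7$, \eqref{eq:count} shows that the total contributions of the near tiles for $n$ and $n'$ differ by $O(s^\lambda/n)$. This proves \eqref{eq:goal}.

\medskip\noindent\emph{Step 4: conclusion.}
Lemma~\ref{lem:arms}(i) gives $q\le C(s/n)^{\lambda-1/10}$, so the right side of \eqref{eq:goal} is at most $Cs^\lambda(s/n)^{9/10}$. Summing over dyadic scales from $1000s$ yields $Z_n(\sigma)\le C(s/n)^\lambda$ for all $n\ge10s$. Now $q\le Z_{\lfloor n/500\rfloor}(\sigma)$ once $n/s$ is large, so in fact $q\le C(s/n)^\lambda$. The right side of \eqref{eq:goal} is therefore at most $Cs^{\lambda+1}/n$. A second dyadic summation shows that $n^\lambda Z_n(\sigma)$ converges at the required rate. The range $10s\le n\le1000s$ only affects the constant. \qed

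\subsection{Proof of Theorems~\ref{thm:main} and~\ref{thm:unif}}
\begin{proof}[Proof of Theorem~\ref{thm:unif}]
Let $m=j+1$, $\lambda=\lambda_m=\beta_j$ and $s=\lceil100r\rceil$. First take $J=J_n$ with $n\ge10s$. Color the right real side of the region between $I$ and $J_n$ blue, and give the left one the color opposite to that of the last arm. The bichromatic edges form a configuration. Consecutive crossings of opposite colors are separated by a crossing strand, and consecutive crossing strands are separated by a monochromatic crossing. Hence $\mathcal E_j(I,J_n)$ is the event that at least $m$ strands join $I$ to $J_n$.

For $S=2^ks$, let $N_S$ be the number of strands in $H_S$ that join $I$ to the top of $H_S$. It is nonincreasing in $S$ and has the parity of $m$. Let $\mathcal A_S$ be the event that $S$ is the first such radius with $N_S=m$. On this event the configuration in $H_S$ defines an $m$-state $\sigma_S$, and the conditional probability of $\mathcal E_j(I,J_n)$ is $Z_n(\sigma_S)$. Since $\lambda_{m+2}\ge\lambda+5/3$, Lemma~\ref{lem:arms}(i) bounds $\Pb[N_S\ge m+2]$, and hence $\Pb[\mathcal A_S]$, by $C(s/S)^{\lambda+3/2}$. Therefore
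\[
\Pb[\mathcal E_j(I,J_n)]=\sum_{S\le n/10}\Eb[Z_n(\sigma_S)\mathbf 1_{\mathcal A_S}]+O\big((s/n)^{\lambda+3/2}\big).
\]
Put $c_j(I)=\sum_S\Eb[c(\sigma_S)\mathbf 1_{\mathcal A_S}]\le Cs^\lambda$. By Proposition~\ref{prop:states},
\[
\big|\Pb[\mathcal E_j(I,J_n)]-c_j(I)n^{-\lambda}\big|\le C\sum_S(s/S)^{\lambda+3/2}(S/n)^{\lambda+1}\le C(s/n)^{\lambda+1}.
\]
A general gate $J$ lies between $J_{n_-}$ and $J_{n_+}$ for integers $n_\pm=n+O(L)$, and the event decreases as the outer gate grows. This proves the theorem when $n/r$ exceeds a constant depending on $L$. For smaller $n$ it follows from $c_j(I)\le Cr^\lambda$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
For $b_j$, obtain $I$ by erasing loops from the chain of sites that borders $C_r^+$ on the outside. For $h_j$, take the sites of the first row that touch $[-r,r]$. In both cases complete the path to a gate by adding real endpoints. Arms from the inner boundary exist exactly when arms from $I$ do. The boundary $C_n^+$ lies between two gates $J_{n_\pm}$ with $n_\pm=n+O(1)$. By Theorem~\ref{thm:unif}, the probability is $c_j(I)n^{-\beta_j}+O(n^{-\beta_j-1})$. If it is positive for all $n$, then \eqref{eq:SW} applies (see also \cite[Section 2]{DGLZ}) and forces $c_j(I)>0$. Otherwise it vanishes for large $n$.
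\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:opt}]
Let $\eta_a(n)$ be the relative error for the shift $a$. Then $1+\eta_a(n)=(1+a/n)^{-\beta_j}(1+\eta_0(n+a))$, so
\[
n\,\eta_a(n)=(n+a)\,\eta_0(n+a)-a\beta_j+o(1).
\]
The function $x\eta_0(x)$ is bounded for large $x$ by Theorem~\ref{thm:main}, and it has at most one limit. Both claims follow.
\end{proof}

\section{Proof of the second-difference estimate}\label{sec:second}
In this section the origin is at $o$ and all radii are powers of $3$. Note that $B(0,0.43r)\subset Q_r\subset B(0,0.87r)$.

\subsection{Twisted states}
Let $m\in\{1,2,3\}$. Lift the defects of an $m$-state on $Q_r$ to the universal cover of $\mathbb C\setminus\{0\}$. A \emph{numbered state} is a state whose lifted defects are labeled by consecutive integers, in order of increasing argument. Write $\sigma^+$ for $\sigma$ with all labels increased by one. Let $V_r^m$ be the complex vector space spanned by the numbered states, subject to
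\[
\sigma^+=\omega^{1-m}\sigma.
\]
Choosing one numbering for each state gives a basis. We use the $\ell^1$ norm in this basis, which does not depend on the choice.

Given $\sigma$, sample a configuration on $Q_R\setminus Q_r$ with free outer boundary. If all legs reach $\partial Q_R$, we obtain a state on $Q_R$, which we number by following the lifted legs. Otherwise we assign the vector $0$. Let $T_{r,R}\sigma\in V^m_R$ be the expectation. The maps $T_{r,R}$ are linear contractions, and $T_{S,R}T_{r,S}=T_{r,R}$.

Let $\Rot$ rotate a numbered state by $+\pi$ on the cover, keeping its labels. It commutes with $T$, and $\Rot^2=\omega^{m(m-1)}=e^{2\pi i\lambda_m}$. Call $\nu\in V_r^m$ \emph{balanced} if
\[
\Rot\nu=-e^{i\pi\lambda_m}\nu.
\]

\begin{proposition}\label{prop:bal}
Let $m\in\{1,2,3\}$ and $c_m=1/(m+4)$. For $r\le R$ and balanced $\nu\in V_r^m$,
\[
\|T_{r,R}\nu\|\le C(r/R)^{\lambda_m+c_m}\|\nu\|.
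\]
\end{proposition}

\begin{proof}[Proof of Proposition~\ref{prop:second}, assuming Proposition~\ref{prop:bal}]
With source $t$, the patterns for $e_0,e_1,e_2$ coincide unless three strands run from $t$ to $\partial Q_R$. Lemma~\ref{lem:arms}(ii) gives the first bound.

When the three strands exist, they define a $3$-state on $Q_R$. Label the strand through $e_k$ by $k$ modulo $3$. This defines an element of $V_R^3$, because shifting the labels by three acts trivially. Its expectation is $T_{3,R}\nu$ for a fixed $\nu\in V_3^3$. The corresponding vector for $t'$ is $T_{3,R}\Rot\nu$. Since $\lambda_3=1$, the vector $\nu+\Rot\nu$ is balanced.

Let $Y$ be a real function of the pattern with $|Y|\le1$. For a numbered $3$-state $\sigma$, let $\mathsf p_k(\sigma)$ be the pattern obtained by connecting defect $k$ to the probe and joining the other two. The function $\Lambda(\sigma)=\sum_{k=0}^2\tau^{-k}Y(\mathsf p_k(\sigma))$ satisfies $\Lambda(\sigma^+)=\omega^{-2}\Lambda(\sigma)$. It is thus a linear functional on $V_R^3$, of norm at most $3$. With $u_k=(\mu_{e_k}+\mu_{e_k'})(Y)$,
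\[
u_0+\tau^{-1}u_1+\tau^{-2}u_2=\Lambda\big(T_{3,R}(\nu+\Rot\nu)\big)=O(R^{-8/7}).
\]
The $u_k$ are real, so $u_k-u_0=O(R^{-8/7})$.
\end{proof}

We prove Proposition~\ref{prop:bal} by induction on $m$. For $m=1$, a balanced vector satisfies $\Rot\nu=-\nu$, so its coefficients sum to zero. Two initial states can be coupled to give the same configuration outside $Q_{3r}$. They then give the same state on $Q_R$, unless more than one strand crosses $Q_R\setminus Q_{3r}$. Lemma~\ref{lem:arms}(ii) settles this case.

From now on $m\in\{2,3\}$, the proposition holds for $m-1$, and $\nu$ is balanced with $\|\nu\|=1$.

\subsection{Reduction to domains with $m$ ends}
Let $N_\rho$ be the number of strands crossing $Q_R\setminus Q_\rho$; it has the parity of $m$. Reveal the ends on $\partial Q_R$, and follow their strands until they return to $\partial Q_R$ or reach $\partial Q_\rho$. Do this for $\rho=R/3,R/9,\dots,3^6r$, stopping as soon as $N_\rho\le m$. The law of this exploration does not depend on the initial state. By Lemma~\ref{lem:arms}(ii), it stops at $\rho$ with probability at most $C(\rho/R)^{6/5}$, and fails to stop with probability at most $C(r/R)^{6/5}$.

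If it stops with $N_\rho<m$, the resulting vector is $0$. If $N_\rho=m$, remove the closed visited triangles from the interior of $Q_R$, and let $\Omega$ be the component containing the origin. This domain is simply connected and contains the interior of $Q_\rho$. Its boundary carries exactly $m$ ends, all on $\partial Q_\rho$. Given the exploration, the configuration in $\Omega\setminus Q_r$ is uniform with these ends prescribed.

Fix a lift $y$ of one of these ends. When no two legs are joined, let $a$ be the label of the lifted leg ending at $y$, and set
\[
Z_\Omega(\sigma)=\Eb\big[\omega^{(1-m)a};\ \text{no two legs are joined}\big].
\]
This is a linear functional on $V_r^m$. The exploration determines the final state up to its numbering. The conditional expectation of the final vector is therefore $Z_\Omega(\sigma)$ times a unit vector that does not depend on $\sigma$. Hence
\begin{equation}\label{eq:reduce}
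\|T_{r,R}\nu\|\le C\sum_\rho(\rho/R)^{6/5}\sup_\Omega|Z_\Omega(\nu)|+C(r/R)^{6/5},
\end{equation}
where the supremum is over the domains that can arise at radius $\rho$.

\begin{lemma}\label{lem:dom}
Fix the ratios $R/r$ and $\rho/r$. Then
\[
\limsup_{r\to\infty}\ \sup_{\Omega,\nu}|Z_\Omega(\nu)|\le C\log(\rho/r)\,(r/\rho)^{\lambda_m+c_{m-1}},
\]
with $C$ independent of both ratios.
\end{lemma}

\begin{proof}[Proof of Proposition~\ref{prop:bal}, assuming Lemma~\ref{lem:dom}]
Let $\psi(r,R)\le1$ be the norm of $T_{r,R}$ on balanced vectors. Since $T$ preserves balance, $\psi(r,R)\le\psi(r,S)\psi(S,R)$. As $\lambda_m+c_{m-1}\le6/5$, \eqref{eq:reduce} and the lemma give
\[
\limsup_{r\to\infty}\psi(r,Kr)\le C(\log K)^2K^{-\lambda_m-c_{m-1}}.
\]
Because $c_m<c_{m-1}$, we can fix $K$ and $r_0$ so that $\psi(r,Kr)\le K^{-\lambda_m-c_m}$ for all $r\ge r_0$. Submultiplicativity completes the proof.
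\end{proof}

\subsection{Proof of Lemma~\ref{lem:dom}}
\noindent\emph{Step 1: two observables.}
Remove the end corresponding to $y$ from the prescription, and put a probe in $\Omega\setminus Q_r$ instead. Let $x_b$, $b\in\mathbb Z$, be the lifts of the other $m-1$ ends, in counterclockwise order along the boundary. Let $z$ be a lift of the probe. If no two legs are joined, then a lifted leg, say with label $a$, ends at $z$, and leg $a+1$ ends at some $x_b$. Define
\[
F^\pm(z)=\Eb\big[\omega^{(1-m)a+(m-1\mp1)b};\ \text{no two legs are joined}\big],
\]
extended linearly from numbered states to $\nu$. Then $|F^\pm|\le1$. A full turn of $z$ replaces $(a,b)$ by $(a+m,b+m-1)$, so $z^\gamma F^+$ and $F^-$ are single-valued. If $z$ is on the boundary between $x_{b-1}$ and $x_b$, planarity determines the second index, and
\begin{equation}\label{eq:bc}
F^-(z)=\tau^bF^+(z).
\end{equation}
For the same reason $|F^+(y)|=|Z_\Omega(\nu)|$. At the ends $x_b$ themselves both observables vanish.

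For the sides $e_0,e_1,e_2$ of any lifted triangle, in counterclockwise order,
\begin{equation}\label{eq:holo2}
\sum_k\tau^{\pm k}F^\pm(e_k)=0.
\end{equation}
We check this as in Lemma~\ref{lem:holo}. If the source has one side in $\xi$, or if two of its curves form a loop that does not surround the origin, the three weights are equal. A loop surrounding the origin traps a leg that does not visit the source, since $m\ge2$, so all three weights vanish. In the remaining case, a nonzero weight requires the three curves to end at $x_b$, defect $a+1$ and defect $a$, for some $a,b$. This is their counterclockwise order. The three positions of the probe give two joined legs, the pair $(a+1,b+1)$ and the pair $(a,b)$. The weights are proportional to $0,\omega^{\mp1},1$, and $\omega^{\mp1}+\tau^{\pm1}=0$. This proves \eqref{eq:holo2}.

\medskip\noindent\emph{Step 2: passage to the limit.}
Take a sequence of triples $(r,\Omega,\nu)$ that realizes the upper limit. Let $\phi$ map the unit disk $\mathbb D$ conformally onto $\Omega$, with $\phi(0)=0$ and $\phi'(0)>0$. It extends continuously to the closed disk. By Koebe's theorems, $\delta=r/\phi'(0)$ is comparable to $r/\rho$ and is less than $1/100$. Moreover $|\phi(w)|\ge0.9r$ on the set $\mathbb A=\{0.95\,\delta\le|w|\le1\}$.

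Define $f^\pm(w)$ on the universal cover of $\mathbb A$ as the value of $F^\pm$ at a side of a triangle containing $\phi(w)$. When $|w|=1$, use the corresponding boundary edge. We claim that these functions are asymptotically equicontinuous as $r\to\infty$.

Fix $w_0\in\mathbb A$ and a small $\eta>0$, and let $U$ be the set of triangles meeting $\phi(\mathbb D\cap B(w_0,\eta))$. Couple two positions of the probe in $U$ by toggling the edges crossed by a path of triangles in $U$. Suppose that at most one leg reaches $U$. Then either two other legs are joined in both configurations, or the same $m-1$ legs end on $\partial\Omega$ without meeting $U$. In the second case these legs determine $(a,b)$. So the two weights agree, and it suffices to show that two legs are unlikely to reach $U$. For $|w_0|<1$ this follows from Lemma~\ref{lem:arms}(ii).

For $|w_0|=1$, Wolff's lemma \cite[Section 2.2]{Po} gives a crosscut $\Gamma$ of $\Omega$, of length at most $CR/\sqrt{\log(1/\eta)}$, that separates $\phi(\mathbb D\cap B(w_0,\eta))$ from the origin. Two legs reaching $U$ contain disjoint strands from $\partial Q_{\rho/3}$ to the triangles meeting $\Gamma$. Close these strands into a Jordan curve in $\Omega$, through $Q_{\rho/3}$ and along $\Gamma$. Its interior lies in $\Omega$, which is simply connected. The sites bordering either strand on the inside are therefore free, and consecutive ones are joined by edges outside $\xi$.

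Consider the graph of free sites on the origin's side of $\Gamma$, at distance between $3$ and $\rho/10$ from $\Gamma$. None of its cycles surrounds the source or the origin, so on this graph $\xi$ comes from critical percolation. We have just found a monochromatic arm across it. This has probability at most $C((\operatorname{diam}\Gamma+1)/\rho)^c$, which proves the claim.

Pass to a subsequence along which $\delta$ converges, $\phi/r$ converges locally uniformly, and $f^\pm$ converge uniformly to continuous functions. We may also assume that the preimages $e^{i\theta_b}$ of the points $x_b$ converge, with $\theta_{b+m-1}=\theta_b+2\pi$. We keep the same notation for the limits. By \eqref{eq:holo2} and Morera's theorem, $f^+$ is holomorphic and $f^-$ is antiholomorphic. By \eqref{eq:bc}, $f^-(e^{i\theta})=\tau^bf^+(e^{i\theta})$ for $\theta_{b-1}<\theta<\theta_b$. We must bound $\sup_{|w|=1}|f^+|$.

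\medskip\noindent\emph{Step 3: reflection.}
Let $\Pi(w)=\prod_{b=1}^{m-1}(1-we^{-i\theta_b})^{1/3}$. Along the unit circle, the argument of each factor increases at rate $1/6$ and jumps by $-\pi/3$ at its zero. So on the arc $\theta_{b-1}<\theta<\theta_b$ we have $\Pi/\overline\Pi=\alpha\,w^\gamma\tau^{-b}$, where $\alpha$ is a constant of modulus one. Define
\[
G(w)=\frac{w^\gamma f^+(w)}{\Pi(w)}\quad(|w|\le1),\qquad
G(w)=\frac{f^-(1/\bar w)}{\alpha\,\overline{\Pi(1/\bar w)}}\quad(|w|\ge1).
\]
The two definitions agree on the circle. The singularities at the points $e^{i\theta_b}$ have order at most $2/3$, even if these points coincide, so they are removable. Thus $G$ is single-valued and holomorphic on a neighborhood of $\{\delta\le|w|\le1/\delta\}$.

On the inner circle $|G|\le C\delta^\gamma$. On the outer circle $|G|\le C$ if $m=2$. If $m=3$, then $|G|\le C\delta^{1/5}$ there, because two legs must cross $Q_{\rho/3}\setminus Q_{3r}$. Let $G_0$ be the constant term of the Laurent series of $G$. Cauchy's estimates for the other coefficients give, in both cases,
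\begin{equation}\label{eq:laurent}
\sup_{|w|=1}|f^+|\le C|G_0|+C\delta^{\lambda_m+1/5}.
\end{equation}
Compute $G_0$ by integrating $G\,dw/w$ along the preimage of the circle $|z|=r$. On this curve, by Koebe's distortion theorem,
\[
w=(\delta z/r)(1+O(\delta)),\qquad dw/w=(1+O(\delta))\,dz/z,\qquad\Pi=1+O(\delta).
\]
Therefore
\begin{equation}\label{eq:G0}
G_0=\delta^\gamma\lim_{r\to\infty}M_r+O(\delta^{1+\gamma}),\qquad M_r=\frac1{2\pi}\int_0^{2\pi}e^{i\gamma\theta}F^+(re^{i\theta})\,d\theta,
\end{equation}
where $F^+$ is evaluated at the edge with the nearest midpoint.

\medskip\noindent\emph{Step 4: the mean value comes from balanced vectors with one leg fewer.}
Let $|z|=r$ and $S\in\{3r,9r,\dots,\rho/3\}$. Consider the event that $S$ is the first of these radii for which the probe is connected to a defect inside $Q_S$, and that the other legs reach $\partial Q_S$. On this event, let $a$ be the label of the leg ending at $z$. Let $\sigma'$ be the resulting $(m-1)$-state on $Q_S$, numbered so that the former leg $a+1$ has label $0$. Let $\nu_S(z)\in V_S^{m-1}$ be the expectation of $\omega^{(1-m)a}\sigma'$ on this event, extended linearly to $\nu$.

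As long as the probe is not connected to a defect and no two legs are joined, $m+1$ strands must cross. Put $p=\lambda_{m-1}+c_{m-1}$, which is $1/5$ for $m=2$ and $1/2$ for $m=3$. Lemma~\ref{lem:arms}(ii) gives $\|\nu_S(z)\|\le C(r/S)^p$ and
\begin{equation}\label{eq:decomp}
F^+(z)=\sum_SZ'\big(T_{S,\rho/3}\,\nu_S(z)\big)+O((r/\rho)^p).
\end{equation}
Here $Z'$ is the functional on $V_{\rho/3}^{m-1}$ defined like $Z_\Omega$, with the ends $x_b$ and with $x_0$ in place of $y$. To check the phase, note that if the leg with new label $0$ ends at $x_b$, then the leg ending at $x_0$ has new label $-b$. Its weight in $Z'$ is $\omega^{(m-2)b}$, as required.

A full turn of $z$ increases $a$ by $m$ and decreases the new labels by $m-1$. It therefore multiplies $\nu_S(z)$ by $\omega^{(1-m)m+(m-2)(m-1)}=e^{-2\pi i\gamma}$. So the integrand in
\[
\bar\nu_S=\frac1{2\pi}\int_0^{2\pi}e^{i\gamma\theta}\nu_S(re^{i\theta})\,d\theta
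\]
is $2\pi$-periodic. The vector $\nu_S(z)$ is defined inside $Q_S$, without reference to $\Omega$, and its construction commutes with the half-turn. Since $\nu$ is balanced, $\Rot\nu_S(z)=-e^{i\pi\lambda_m}\nu_S(e^{i\pi}z)$. Shifting $\theta$ by $\pi$ gives
\[
\Rot\bar\nu_S=-e^{i\pi(\lambda_m-\gamma)}\bar\nu_S=-e^{i\pi\lambda_{m-1}}\bar\nu_S.
\]
Thus $\bar\nu_S$ is balanced. Integrating \eqref{eq:decomp} and using the induction hypothesis,
\[
|M_r|\le C\sum_S(r/S)^p(S/\rho)^p+C(r/\rho)^p\le C\log(\rho/r)\,(r/\rho)^p.
\]
Finally, $\gamma+p=\lambda_m+c_{m-1}\le\min(\lambda_m+1/5,\,1+\gamma)$. The lemma follows from \eqref{eq:laurent} and \eqref{eq:G0}. \qed

\appendix
\section{Proof of Lemma~\ref{lem:arms}}\label{app:A}
(i) The semi-annulus is simply connected, so by \eqref{eq:gauge} its strands are the interfaces of a coloring. Between $k$ crossing strands lie $k-1$ alternating arms of free sites, and $\beta_{k-1}=\lambda_k$.

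\medskip
(ii) We may assume that the annulus is bounded by two lattice cycles. By \eqref{eq:gauge}, the configuration in it is uniform among those with a given parity of the number of inner ends. This is also the parity of the number of crossing strands. In the even case the strands are percolation interfaces, and the two-arm and four-arm bounds apply.

For the odd case we use color switching, in a form close to the proof of H\"older continuity in \cite{KS}. There are equally many odd and even configurations. It thus suffices, for $k\in\{2,4\}$, to inject the odd ones with at least $k+1$ crossings into the even ones with at least $k$.

Inspect the inner boundary edges in a fixed order. Follow the strand from each end found, inspecting all sides of the triangles it visits, and stop when a strand $\Gamma_1$ reaches the outer boundary. The other crossing strands $\Gamma_2,\Gamma_3,\dots$, listed counterclockwise, use only uninspected edges. Among the dual paths across the annulus that use only uninspected edges, take the first one counterclockwise from $\Gamma_1$, and toggle its edges. This changes the parity. The path lies weakly before $\Gamma_2$, so $\Gamma_1,\Gamma_3,\Gamma_4,\dots$ survive. The inspection is unchanged, so the toggled path can be recovered and the map is injective.

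\medskip
(iii) Of two crossing strands, the one farther from the real axis has free sites on both sides. They form two arms of opposite colors in the quadrant. Fix the order of the colors, and let $P$ be the probability of these arms. Reflecting in the line $\re z=x+3$ and exchanging the colors gives an independent event of the same probability. Together the two events give four alternating arms in the half-plane. Since $\beta_4=10/3$, we get $P^2\le C(r/R)^3$. \qed

\section{Proof of Lemma~\ref{lem:kernel}}\label{app:B}
On the upper half-plane, using principal branches, let
\[
f(\zeta)=\frac{\zeta^{\gamma-1}}{1-\zeta^2}\,\hyp\big(\gamma-1,-\tfrac16;\gamma+\tfrac16;\zeta^2\big),\qquad f^*(\zeta)=-\zeta^{-2}\,\overline{f(1/\bar\zeta)}.
\]
With $\kappa=\omega^{1-m}/(1+\omega)$, define $g=w_{\bar\kappa f^*,\,\kappa f}$. Thus $g(\zeta;A_i)=\omega^{i-m}f(\zeta)$.

We have $f(-\bar\zeta)=-\omega^{m-1}\overline{f(\zeta)}$, and hence $f^*(-\bar\zeta)=-\omega^{1-m}\overline{f^*(\zeta)}$. Together with $\bar\kappa=\omega^{2m-1}\kappa$, this gives (a). Along the unit circle $f^*d\zeta=\overline{f\,d\zeta}$, which gives the first part of (b).

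The connection formula between $0$ and $1$ \cite[\S15.8]{DLMF} shows that $f=f_0+f_1$ in the first quadrant, where
\[
f_0=\frac{u(\zeta)}{1-\zeta^2},\qquad f_1=\frac{(\zeta^{-1}-\zeta)^{1/3}}{\zeta}\,v(\zeta),
\]
and
\[
u=u_0\,\zeta^{\gamma-1}\hyp\big(\gamma-1,-\tfrac16;-\tfrac13;1-\zeta^2\big),\qquad
v=v_0\,\zeta^{\gamma+1/3}\hyp\big(\gamma+\tfrac13,\tfrac76;\tfrac73;1-\zeta^2\big).
\]
Here $v_0$ is real and
\[
u_0=\frac{\Gamma(\gamma+1/6)\,\Gamma(4/3)}{\Gamma(7/6)\,\Gamma(\gamma+1/3)}>0.
\]
The functions $u,v$ are holomorphic for $\re\zeta>0$ and real on $(0,\infty)$. They are invariant under $\zeta\mapsto1/\zeta$, by Pfaff's identity
\[
\hyp(a,b;2b;1-x)=x^{-a}\,\hyp(a,b;2b;1-1/x).
\]
Seen from the first quadrant, $\zeta^{-1}-\zeta$ has argument $0$ on $(0,1)$ and $-\pi$ on $(1,\infty)$. It follows that $f^*=f_0-\omega f_1$. Therefore $g=f_0\mathbf w_0+f_1\mathbf w_1$, with $\mathbf w_0=w_{\bar\kappa,\kappa}$ and $\mathbf w_1=w_{-\omega\bar\kappa,\kappa}$. Substitution gives
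\[
\mathbf w_0(A_m)=\mathbf w_0(B_m)=\mathbf w_0(B_{m-1})=1,\qquad\mathbf w_1(A_m)=1,\qquad\mathbf w_1(B_m)=0.
\]
This proves (c) with $\varkappa=u_0/2$. Since $f_0$ and $f_1$ are real-analytic and real on $(0,1)$, it also proves the second part of (b) and, with (a), the analytic continuation.

The first estimate in (d) is clear from the definition of $f$. The parameters $\gamma-1$ and $-1/6$ do not differ by an integer. By the connection formula at infinity, $f$ is therefore a combination of $\zeta^{-\gamma-1}$ and $\zeta^{\gamma-8/3}$, each multiplied by a convergent series in $\zeta^{-2}$. So near $0$, $f^*$ is a combination of $\zeta^{\gamma-1}$ and $\zeta^{2/3-\gamma}$, each multiplied by a convergent series in $\zeta^2$. This gives the second estimate. \qed

\end{document}
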